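\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pk}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Gaussian fields with slowly varying dependence structure]{Extremes of Gaussian random fields with slowly varying dependence structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

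{\bf Abstract:}
We find the exact asymptotics of
\[
\pk{\sup_{\bt\in\cA}X(\bt)>u},\quad u\to\infty,
\]
for centered Gaussian fields on $\cA\subset\R^n$ whose correlation approaches $1$ more slowly than any power of the distance. This is the case $\alpha=0$ of Pickands' theorem. It reaches the Dudley--Fernique boundary of sample continuity, and the fields have no continuous tangent process. The standard deviation may be any positive H\"older function. The formula contains a factor governed by the first zero of the Airy function, and Pickands' constant is replaced by a constant that depends only on $n$. We apply the result to logarithmic correlations and to chi fields.

\section{Introduction}

Consider a continuous centered Gaussian field $X(\bt)$, $\bt\in\cA\subset\R^n$, with correlation function $r$ and maximal variance $1$, and write $\Psi$ for the standard normal tail. Exact asymptotics of
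\begin{equation}\label{tail}
\pk{\sup_{\bt\in\cA}X(\bt)>u},\quad u\to\infty,
\end{equation}
for non-smooth $X$ go back to Pickands \cite{Pic}, who treated stationary processes with $1-r(t)\sim|t|^\alpha$, $\alpha\in(0,2]$. Qualls and Watanabe \cite{QW} allowed regular variation with index $\alpha>0$, and the theory for fields with non-constant variance is set out in \cite{Pit}. Later work has weakened the structural assumptions. Bai, D\c{e}bicki and Liu \cite{BDL} let the variance be maximal on a Jordan set and the correlation be neither additive nor locally stationary. Novikov \cite{Nov} treats variances with a product term.

In all these results the exponents are positive. The field then has a continuous scaling limit, and the ratio of \eqref{tail} to $\Psi(u)$ grows at most polynomially. Sample continuity needs much less. It holds, for instance, if
\begin{equation}\label{log}
1-r(\bt,\bt')=\Big(\ln\frac1{|\bt-\bt'|}+o(1)\Big)^{-\beta},\quad |\bt-\bt'|\to0,
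\end{equation}
with $\beta>1$. For such rough fields, entropy methods give upper and lower bounds \cite{AS,Sam}, and Lifshits \cite{Lif} relates \eqref{tail} to the Laplace transform of the supremum. As far as we know, the exact asymptotics have not been found, even for stationary processes on the line. One cannot simply let $\alpha\to0$ in Pickands' theorem, because its constant degenerates; see \cite{Har}.

In this paper we settle the case $\alpha=0$, in every dimension, under a smoothness condition on the modulus. For example, if $X$ has unit variance and satisfies \eqref{log} with $\beta>3$, then
\[
\pk{\sup_{\bt\in\cA}X(\bt)>u}\sim C\,v_n(\cA)\,u^{\frac4{3(\beta+1)}}
\exp\Big(c_1u^{\frac2{\beta+1}}-c_2u^{\frac2{3(\beta+1)}}\Big)\Psi(u),
\]
where $v_n$ is Lebesgue measure and $c_1,c_2>0$ are explicit. Theorem \ref{main} covers all $\beta>1$, as well as moduli such as $\exp(-|\ln|\bt||^{\beta})$, $\beta<1$. It differs from the classical results in three ways.\\
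$\diamond$ A high excursion is built from a diverging number of scales. This produces the exponential factors, and $c_2$ contains the first zero of the Airy function.\\
$\diamond$ A single constant $\mathcal H_n$ serves for all moduli, up to an explicit factor.\\
$\diamond$ No structure is needed for the variance or for the set where it is maximal. The three regimes distinguished in \cite{Pit,BDL} collapse to one.

The proof starts from the observation that the exceedance probability of a stationary field over a box is concave in each side length. As a function of the scale and the level, it therefore solves an exact equation of Fisher--KPP type. The nonlinear term is unknown, but it is bounded by a double exceedance probability.

The analysis of this equation borrows from work on branching processes. The Airy correction is known for branching Brownian motion and random walk with decreasing variance \cite{FZ,NRR,Mal,MZ}. The closest result is that of Maillard and Zeitouni \cite{MZ}, who work on a tree with a finite horizon and obtain the centering up to $O(1)$ and a range of the tail up to constant factors. Here we need a Euclidean index set, infinitely many scales, and precision $1+o(1)$. We treat the nonlinear term as a source, as in \cite{BBD}. Our equation for the amplitude is a deterministic counterpart of the logarithmic drift in \cite{BBS,MS}. The comparison with conditionally independent boxes follows \cite{Mad,DRZ}, and the reference field is a cone construction as in \cite{BM}.

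Section 2 states the main result and Section 3 gives two applications. These are proved in Sections 4--6. The proof of one a priori estimate is deferred to the Appendix.

\section{Main result}

Let $\cA\subset\R^n$, $n\ge1$, be a finite union of convex bodies, that is, of compact convex sets with nonempty interior. Let $X(\bt)$, $\bt\in\cA$, be a continuous centered Gaussian field with standard deviation $\sigma$ and correlation $r$. We make two assumptions.

\medskip
{\bf A1}: We have $r(\bt,\bt')<1$ for $\bt\ne\bt'$ and, uniformly as $|\bt-\bt'|\to0$,
\begin{equation}\label{corr}
1-r(\bt,\bt')=w\big(-2n\ln|G(\bt)(\bt-\bt')|+o(1)\big).
\end{equation}
Here $G$ is a continuous function with values in the invertible $n\times n$ matrices, and $w\in C^3[s_0,\infty)$ satisfies $w'<0$ and $w(\infty)=0$. Moreover, the functions
\[
q=\sqrt{-w'},\qquad \ep=-q'/q
\]
satisfy, as $s\to\infty$,
\begin{equation}\label{reg}
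0<\ep(s)\to0,\qquad (1/\ep)'(s)\to\theta\in[0,1],\qquad \int_{s_0}^\infty q(s)\,ds<\infty .
\end{equation}

{\bf A2}: The function $\sigma$ is positive and H\"older continuous, and $\max_{\cA}\sigma=1$.

\medskip
For $w(s)=e^{-\alpha s/(2n)}$, condition \eqref{corr} is Pickands' condition and $\ep=\alpha/(4n)$. Thus $\ep\to0$ expresses $\alpha=0$. Given the first two conditions in \eqref{reg}, the third is equivalent to the Dudley--Fernique condition $\int^\infty\sqrt{w(s)/s}\,ds<\infty$. Admissible choices of $w$ include $s^{-\beta}$ with $\beta>1$, $s^{-1}(\ln s)^{-\beta}$ with $\beta>2$, and $\exp(-s^\beta)$ with $0<\beta<1$.

Let $-a=-2.338\ldots$ be the largest zero of the Airy function $\Ai$, and put
\[
\kappa(s)=2^{-1/3}a\,\ep(s)^{2/3},\qquad b(s)=\int_s^\infty q(v)(1-\kappa(v))\,dv .
\]
For large $u$ let $s_u$ be the solution of
\begin{equation}\label{su}
u=b(s)+\frac{1-w(s)}{q(s)} .
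\end{equation}
It is unique, since the right side has derivative $q\kappa+(1-w)\ep/q$, which is positive for large $s$.

\begin{theo}\label{main}
There is a constant $\mathcal H_n\in(0,\infty)$, depending only on $n$, such that under {\bf A1-A2}, as $u\to\infty$,
\[
\pk{\sup_{\bt\in\cA}X(\bt)>u}\sim\Theta(u)\int_{\cA}|\det G(\bt)|\,e^{-u^2(1-\sigma(\bt))}\,d\bt,
\]
where
\[
\Theta(u)=\mathcal H_n\,e^{\theta/2}\,\ep(s_u)^{-2/3}\,e^{s_u/2}\,
\Psi\bigg(\frac{u-b(s_u)}{\sqrt{1-w(s_u)}}\bigg).
\]
\end{theo}

\begin{remark}
i) The constant $\mathcal H_n$ is given in \eqref{Hn} in terms of a limit law for the maximum over a small cube. We do not evaluate it in closed form.\\
ii) The term $o(1)$ in \eqref{corr} cannot be replaced by $O(1)$, since multiplying $G$ by a constant changes the asymptotics. In particular, the asymptotic equivalence class of $1-r$ does not determine the asymptotics of \eqref{tail}.
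\end{remark}

\section{Applications}

\subsection{Logarithmic correlations}
Condition \eqref{log} is \eqref{corr} with $G$ the identity and $w(s)=(s/2n)^{-\beta}$.

\begin{prop}\label{P1}
Let $w(s)=(s/2n)^{-\beta}$ with $\beta>1$, and put $S=2n(\beta u^2/2n)^{1/(\beta+1)}$. Then, as $u\to\infty$,
\[
\frac{\Theta(u)}{\Psi(u)}\sim\mathcal H_n\,e^{\frac1{\beta+1}}\Big(\frac{2S}{\beta+1}\Big)^{2/3}
\exp\bigg(\frac{(\beta+1)^2}{2\beta(\beta-1)}S-\frac{3a(\beta+1)^{2/3}}{3\beta+1}S^{1/3}+O\Big(\frac{S^2}{u^2}\Big)\bigg).
\]
The error term tends to $0$ if $\beta>3$.
\end{prop}

For $\beta\le3$ the exponent has further terms, which are obtained by expanding the solution of \eqref{su}.

\subsection{Chi fields}
Let $X_1,\ldots,X_m$ be independent copies of $X$ and let $\chi=(X_1^2+\cdots+X_m^2)^{1/2}$. For positive exponents, the tail of $\sup\chi$ is studied in \cite{Pit,BDL}.

\begin{prop}\label{P2}
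Suppose that {\bf A1} holds, that $\sigma\equiv1$, and that $|r(\bt,\bt')|<1$ for $\bt\neq\bt'$. Then, as $u\to\infty$,
\[
\pk{\sup_{\bt\in\cA}\chi(\bt)>u}\sim\frac{2^{(3-m)/2}\sqrt\pi}{\Gamma(m/2)}\,u^{m-1}\,\Theta(u)\int_{\cA}|\det G(\bt)|\,d\bt .
\]
\end{prop}

\section{Proof of Theorem \ref{main}}

The letters $C,c$ stand for positive constants whose values may change, and $\zeta$ is a standard normal variable. Estimates are meant for large $s$. We use the inequalities of Slepian, Borell--TIS and Dudley \cite{AT}, and interior $L^p$ estimates for parabolic equations \cite{Lie}.

Put $f(z)=\Ai(z-a)/\Ai'(-a)$. The operator $-d^2/dz^2+z$ on $(0,\infty)$ with the Dirichlet condition has simple discrete spectrum. Its lowest eigenvalue is $a$, with eigenfunction $f>0$. Moreover \cite{VS}, $f'(0)=1$, $f'(z)/f(z)\sim-\sqrt z$ as $z\to\infty$, and
\begin{equation}\label{airy}
\int_0^\infty f^2\,dz=1,\qquad \int_\R e^{pz}f(z)\,dz=\frac{e^{ap+p^3/3}}{\Ai'(-a)},\quad p>0 .
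\end{equation}

\subsection{A reference field and its equation}

Write $\vartheta=(1/\ep)'$, $h=(2\ep)^{1/3}$ and $\ell_s=e^{-s/(2n)}$, so that $\kappa=ah^2/2$. Increase $s_0$ so that $w\le\frac12$, $\ep\le\frac1{8n}$ and $-\frac1{10}\le\vartheta\le\frac{11}{10}$. Since $q'=-\ep q$ and $\ep'=-\vartheta\ep^2$, both $q$ and $\ep$ change by bounded factors on $[s,s+1/\ep(s)]$. Hence $q/\ep\le C\int_s^\infty q$. Using also $(q^2/\ep)'=-(2-\vartheta)q^2$ and the monotonicity of $q$, we get
\begin{equation}\label{basic}
q/\ep\to0,\qquad cq^2/\ep\le w\le Cq^2/\ep,\qquad sq(s)\to0,\qquad sw(s)\to0 .
\end{equation}

Let $B$ be a ball centered at the origin and put $k(\bt)=v_n(B\cap(B+\bt))/v_n(B)$. This function is radial, nonincreasing, Lipschitz and compactly supported. Choose the radius of $B$ so that
\[
\int_0^\infty\big(1_{\{v\le1\}}-k(v\boldsymbol e)\big)\frac{dv}v=0,\qquad |\boldsymbol e|=1 .
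\]
For a white noise $\mathcal W$ on $[s_0,\infty)\times\R^n$ and $s_0\le s\le\infty$, set
\[
Y_s(\bt)=\int_{s_0}^s\int_{B+\bt/\ell_v}\frac{q(v)}{\sqrt{v_n(B)}}\,\mathcal W(dv,d\bz),\qquad
\gamma_s(\bt)=\int_{s_0}^sq(v)^2\big(1-k(\bt/\ell_v)\big)dv,
\]
and $\gamma=\gamma_\infty$. The covariance of $Y_s$ is $w(s_0)-w(s)-\gamma_s(\bt-\bt')$.

For $v\le s$ we have $q(v)^2\le q(s)^2e^{(s-v)/(4n)}$. By dominated convergence and the choice of $B$,
\begin{equation}\label{gam}
\gamma(\bt)=w(s)+o(q(s)^2)=w(s+o(1))\quad\text{for }|\bt|=\ell_s .
\end{equation}
Since $w(s)/s\le Cq(s)^2$, Dudley's theorem shows that $Y_\infty$ is continuous. By martingale convergence, $Y_s\to Y_\infty$ locally uniformly along integer $s$. Our reference field is the stationary field $Z$ with covariance $1-\gamma$, obtained by adding an independent Gaussian constant to $Y_\infty$.

Let $Q_s=[0,\delta_0\ell_s]^n$, and call its translates $s$-cubes. The balls $B+\bt/\ell_v$, $\bt\in4Q_s$, have a common part of relative volume at least $1-C\delta_0\ell_s/\ell_v$. Thus, on $4Q_s$, the field $Y_{s+1}$ has an independent constant summand of variance at least $\int_{s_0}^{s+1}q^2-C\delta_0q(s)^2$, where $C=C(n)$. Fix $\delta_0=\delta_0(n)\le1/(2\sqrt n)$ so that this exceeds $w(s_0)-w(s)$. Then
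\begin{equation}\label{psd}
w(s)-w(s')-\gamma_{s'}(\bt-\bt')\ \text{ is a covariance on }4Q_s\text{ for }s+1\le s'\le\infty .
\end{equation}
Let $Z_s$ be the centered Gaussian field on $4Q_s$ with covariance $w(s)-\gamma$, and define
\[
U(s,x)=\pk{\sup_{Q_s}Z_s>x},\qquad
\cP_{s,s'}\phi(x)=e^{(s'-s)/2}\,\E\,\phi\big(x-\sqrt{w(s)-w(s')}\,\zeta\big).
\]
We write $U(s)$ for the function $U(s,\cdot)$.

\begin{lem}\label{two}
Let each of the compact sets $I,J$ lie in an $s$-cube, and let $v\ge w(s)$. Suppose that a continuous centered Gaussian field $Z'$ has covariance $v-\gamma$ on $I$ and on $J$, and covariance at most $v-w(s)$ between them. Then
\[
\pk{\sup_IZ'>x,\ \sup_JZ'>x}\le\E\big[U_I(x')\,U(s,x')\big],\qquad x'=x-\sqrt{v-w(s)}\,\zeta .
\]
Here $U_I\le U(s)$ is the exceedance probability of $Z_s$ over a translate of $I$ in $Q_s$.
\end{lem}

\begin{proof}
Raise the covariances between $I$ and $J$ to $v-w(s)$. The marginal laws do not change, so by Slepian's inequality the joint probability does not decrease. The new field is a common constant plus two independent copies of $Z_s$.
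\end{proof}

If $Z'$ has covariance $v-\gamma$ throughout, then by \eqref{gam} the lemma applies whenever $\operatorname{dist}(I,J)\ge2\ell_s$.

Let $D(s,x)$ be the probability that $Z_s$ exceeds $x$ both on $Q_s$ and on a given $s$-cube sharing a face with it. Put $\cL=\partial_s+\frac12q^2\partial_x^2+\frac12$.

\begin{lem}\label{pde}
For $1\le\lambda\le2$ we have $\pk{\sup_{\lambda Q_s}Z_s>x}\le\lambda^nU(s,x)$. The function $U$ is continuous, and the distribution $N=\cL U$ is a function with $0\le N\le CD$. In particular,
\begin{equation}\label{duh}
U(s)=\cP_{s,s'}U(s')-\int_s^{s'}\cP_{s,v}N(v)\,dv,\qquad s<s' .
\end{equation}
\end{lem}

\begin{proof}
Let $p(L)$ be the probability that $Z_s$ exceeds $x$ on a box, as a function of one side length $L$. The increment $p(L+l)-p(L)$ is the probability of an exceedance in the last slab of thickness $l$ and none in the preceding slab of thickness $L$. By stationarity it is nonincreasing in $L$. Since $p$ is monotone, it is concave. As $p\ge0$, the first claim follows, and for $0<\lambda<1$
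\[
\lambda p(L)\le p(\lambda L)\le\lambda p(L)+(1-\lambda)\big(2p(L)-p(2L)\big).
\]
Here $2p(L)-p(2L)$ is the probability of exceedances in two adjacent boxes.

Apply this to the $n$ sides of $Q_s$ in turn, with $\lambda=e^{-\tau/(2n)}$ and $\tau\le1$. On $Q_{s+\tau}$, the field $Z_s$ has the law of $Z_{s+\tau}+\sqrt{w(s)-w(s+\tau)}\,\zeta$. We obtain
\[
0\le\cP_{s,s+\tau}U(s+\tau)-U(s)\le C\tau D(s).
\]
The function $\cP_{s,s'}U(s')(x)$ is continuous in $(s,x)$ for $s<s'$, so $U$ is continuous. Now divide by $\tau$ and let $\tau\to0$ in the sense of distributions.
\end{proof}

Next we pass to a moving frame. For a fixed $\mu\in\R$ put $x=b+q(y+\mu)$ and $\nu=1-\kappa+\mu\ep$. Then $\partial_sy=\nu+\ep y$ at fixed $x$. It follows that $\cL(e^{-\nu y}V)=e^{-\nu y}\cM_\mu V$ for $V=V(s,y)$, where
\begin{equation}\label{M}
\cM_\mu=\partial_s+\tfrac12\partial_y^2+\ep y\,\partial_y+\kappa-\ep y-\mu\ep+\rho
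\end{equation}
and
\[
\rho=-\tfrac12(1-\nu)^2+\big((1-\nu)\ep-\nu'\big)y=O\big(h^4(1+h|y|)\big).
\]
Outside the Appendix we take $\mu=0$. Thus $\cM_0W=g$, where
\[
W(s,y)=e^{(1-\kappa)y}U(s,b+qy),\qquad g(s,y)=e^{(1-\kappa)y}N(s,b+qy).
\]

\begin{lem}\label{apriori}
We have $W(s,y)\le C(1+y)\exp(-c(hy)^{3/2})$ for $y\ge0$, and $W(s,y)\ge cy$ for $0\le y\le1/h$.
\end{lem}

The proof is in the Appendix. The lemma implies that, for each $\eta\in(0,1)$,
\begin{equation}\label{crude}
U(s,b+qy)\le C_\eta\min\big(1,e^{-(1-\eta)y}\big),\qquad y\in\R .
\end{equation}

\begin{lem}\label{source}
There is $c_0>0$ such that $0\le g(s,y)\le Ce^{-2c_0|y|}$.
\end{lem}

\begin{proof}
Fix a small $\eta>0$. For $y\le0$ and for $y\ge\eta^2/\ep$, use $N\le CU$ and Lemma \ref{apriori}, noting that $(hy)^{3/2}\ge\eta y$ in the second case.

Let $0\le y\le\eta^2/\ep$, $T=\lceil y\rceil$ and $x=b+qy$. Take two points in adjacent $s$-cubes. If their distance is less than $3\ell_{s+T}$, they are that close to the common face. Otherwise, for some integer $0\le j\le T$, they lie in two cubes of the grid of $(s+j)$-cubes whose distance is between $2\ell_{s+j}$ and $C\ell_{s+j}$. These cubes are near the common face, so there are at most $Ce^{j/2-j/(2n)}$ such pairs. Lemma \ref{two} gives
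\[
D(s)\le C\sum_{j=0}^Te^{-j/(2n)}\,\cP_{s,s+j}\big[U(s+j)^2\big]+Ce^{-T/(2n)}\,\cP_{s,s+T}U(s+T).
\]

Let $y'$ be the moving coordinate at scale $s+j$ of the point $x-\sqrt{w(s)-w(s+j)}\,\zeta$. It is Gaussian with mean at least $y+(1-\eta^2)j$ and variance at most $(1+C\eta^2)j$. Hence
\[
e^{j/2}\,\E e^{-(1\pm\eta)y'}\le e^{-(1\pm\eta)y+C\eta^2j},
\]
with an absolute constant $C$. By \eqref{crude}, $U^2\le C_\eta e^{-(1+\eta)y'}$ and $U\le C_\eta e^{-(1-\eta)y'}$. If $C\eta^2+2\eta<1/(2n)$, we conclude that $D(s,x)\le C_\eta e^{-(1+\eta)y}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

There are three steps. We first find the limit of $W$, then deduce the asymptotics for $Z$ on small sets, and finally sum over a partition of $\cA$.

\subsubsection{\bf Step 1}
We show that there is $\mathfrak b\in\R$, depending only on $n$, such that
\begin{equation}\label{profile}
\lim_{s\to\infty}hW(s,z/h)=A_*f(z)\quad\text{for }z>0,\qquad A_*=e^{\mathfrak b-(1-\theta)/2}.
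\end{equation}
Define the amplitude
\[
A(s)=h^2\int_\R W(s,y)f(hy)\,dy .
\]
By Lemma \ref{apriori}, $c\le A(s)\le C$. Take any sequence $s_j\to\infty$ along which $A(s_j)$ converges to some $A$, and write $h_j=h(s_j)$.

\medskip
{\it\underline{The outer limit}}.
Consider $F_j(t,z)=h_jW(s_j+t/h_j^2,z/h_j)$. By \eqref{M}, Lemmas \ref{apriori} and \ref{source}, and interior estimates, these functions are precompact for locally uniform convergence on $\R\times(0,\infty)$. Every limit $F$ satisfies
\[
\partial_tF+\tfrac12\big(\partial_z^2F-(z-a)F\big)=0,\qquad 0\le F\le Cz\,e^{-cz^{3/2}} .
\]
The coefficient of $F(t,\cdot)$ on the Dirichlet eigenfunction with eigenvalue $a'$ is a multiple of $e^{(a'-a)t/2}$. It is bounded on $\R$, so it vanishes unless $a'=a$. Thus $F$ is a constant multiple of $f$. By \eqref{airy} and the definition of $A(s)$,
\begin{equation}\label{outer}
F_j(t,z)\to Af(z).
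\end{equation}
In particular, $A(s_j+\tau)\to A$ for every fixed $\tau$.

\medskip
{\it\underline{The inner limit}}.
Passing to a subsequence, we may assume that $W(s_j+\tau,y)\to W_\infty(\tau,y)$ locally uniformly on $\R^2$. We claim that
\begin{equation}\label{match}
|W_\infty(\tau,y)-Ay|\le C,\qquad \tau\in\R,\ y\ge0 .
\end{equation}
Replacing $s_j$ by $s_j+\tau$, we may take $\tau=0$. Fix $\eta\in(0,1)$ and put $L=\eta/h_j$. On the rectangle $[s_j,s_j+h_j^{-2}]\times[0,L]$, the function $\widetilde W=e^{\ep y^2/2}W=(1+O(h_j))W$ satisfies
\[
\partial_s\widetilde W+\tfrac12\partial_y^2\widetilde W+O(h_j^2)\widetilde W=O(e^{-2c_0y}).
\]
Apply the Feynman--Kac formula with a Brownian motion started at $y$ and stopped on leaving the rectangle. The exponential weight is bounded.

The source and the side $y=0$ contribute at most $C$, since the Green function of the half-line at $(y,y')$ is at most $2y'$. The final time is reached with probability at most $C(y/L)e^{-c/\eta^2}$, and there $W\le CL$. Without the time limit, the motion exits at $L$ with probability $y/L$, and the conditional mean duration is at most $L^2$. By \eqref{outer}, the side $y=L$ therefore contributes $Ay(f(\eta)/\eta+O(\eta^2))+o(1)$. Letting $j\to\infty$ and then $\eta\to0$ proves \eqref{match}.

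\medskip
{\it\underline{Uniqueness of the inner limit}}.
Put $U_\infty=e^{-y}W_\infty$. We show that there is a function $\Phi$, depending only on $n$, such that
\begin{equation}\label{Phi}
U_\infty(\tau,y)=\Phi(y-\ln A).
\end{equation}

Fix $\eta\in(0,\frac13)$ and an integer $m\ge2$. Put $T=2n\ln m$ and $s'=s+T$, and let $l=\delta_0\ell_{s'}$ be the side of $Q_{s'}$. For $\lambda\in[1,2]$, let $p_\lambda(x)$ be the probability that $Z_s$ exceeds $x$ on one of the cubes
\[
Q_{s'}+\lambda l\bi,\qquad \bi\in\{0,\ldots,m-1\}^n .
\]
No distance decreases when $\lambda$ grows. By Slepian's inequality and Lemma \ref{pde},
\begin{equation}\label{spread}
U(s,x)=p_1(x)\le p_\lambda(x)\le\lambda^nU(s,x).
\end{equation}

We compare the configurations $\lambda=1+\eta$ and $\lambda=1+3\eta$ with a third field. On the cube with index $\bi$, this field equals $\xi_{\bi}$ plus an independent copy of $Z_{s'}$. Here $\xi$ is a centered Gaussian vector with covariance
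\[
w(s)-w(s')-\gamma_{s'}\big((1+2\eta)l(\bi-\bj)\big),
\]
which exists by \eqref{psd}. The exceedance probability of the third field is
\[
\tilde p(x)=1-\E\prod_{\bi}\big(1-U(s',x-\xi_{\bi})\big).
\]

The three fields have the same covariance within each cube. Between cubes, there are constants $K,K'$ depending on $\eta$ but not on $m$ with the following properties.\\
$\diamond$ If $|\bi-\bj|\ge K$, the covariance of the third field equals $w(s)-\gamma((1+2\eta)l(\bi-\bj))$. It is at most that for $\lambda=1+\eta$ and at least that for $\lambda=1+3\eta$.\\
$\diamond$ If $0<|\bi-\bj|<K$, then by \eqref{gam} all three covariances are at most $w(s)-w(s'+K')$, and they differ by at most $C_\eta q(s)^2$.

Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\eta,\infty)$. Write $M_{\bi}$ for the maximum over the cube with index $\bi$, and set $\Pi=\prod_{\bi}\varphi((M_{\bi}-x)/q)$ with $q=q(s)$. For $\bi\ne\bj$,
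\[
0\le\frac{\partial^2\Pi}{\partial M_{\bi}\,\partial M_{\bj}}\le C_\eta q^{-2}\,1_{\{M_{\bi}>x,\,M_{\bj}>x\}} .
\]
Interpolate linearly between the covariances, first on finite subsets of the cubes. By Gaussian integration by parts, the derivative of $\E\Pi$ is half the sum of the covariance differences times the expected mixed derivatives. Only points in different cubes contribute. The pairs with $|\bi-\bj|\ge K$ contribute with a fixed sign. For the other $O(m^n)$ pairs, cover both cubes by $(s'+K')$-cubes and apply Lemma \ref{two} to the interpolated field. Since $m^n=e^{T/2}$, we get
\begin{equation}\label{interp}
p_{1+\eta}(x+\eta q)\le\tilde p(x)+R,\qquad \tilde p(x+\eta q)\le p_{1+3\eta}(x)+R,
\end{equation}
where $R=C_\eta\cP_{s,s'+K'}[U(s'+K')^2](x)$.

Now take $x=b+qy$ and $s=s_j\to\infty$. We will use that the density of $y+t-\sqrt t\,\zeta$ at a point $v$ is at most
\begin{equation}\label{dens}
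t^{-1/2}e^{-t/2}e^{v-y}.
\end{equation}
With \eqref{crude} and $t=T+K'$, this gives $\limsup R\le C_{\eta,y}T^{-1/2}$.

The vector $\xi/q(s)$ converges in law to a Gaussian vector $\xi^0$ with covariance
\[
T-\int_{-\infty}^0\Big(1-k\big(e^{v/(2n)}(1+2\eta)\delta_0(\bi-\bj)\big)\Big)dv,
\]
which does not depend on $w$. With $y_{\bi}=T-\xi^0_{\bi}$, it follows that
\[
\tilde p(x)\to1-\E\prod_{\bi}\big(1-U_\infty(T,y+y_{\bi})\big).
\]
By \eqref{dens} and a union bound, $\min y_{\bi}\to\infty$ in probability as $m\to\infty$. By \eqref{match}, the last limit therefore equals $\Phi_{m,\eta}(y-\ln A)+o(1)$ as $m\to\infty$, where
\[
\Phi_{m,\eta}(y)=1-\E\exp\Big(-e^{-y}\sum_{\bi}\max(y_{\bi},0)\,e^{-y_{\bi}}\Big).
\]
Combining \eqref{spread} and \eqref{interp}, we obtain, as $m\to\infty$,
\[
U_\infty(0,y+\eta)-o(1)\le\Phi_{m,\eta}(y-\ln A)\le(1+3\eta)^nU_\infty(0,y-\eta)+o(1).
\]
Let $(A',U'_\infty)$ be another limit, possibly for another $w$, and let $y'-\ln A'=y-\ln A$. Then
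\[
U_\infty(0,y+\eta)\le(1+3\eta)^nU'_\infty(0,y'-\eta).
\]
Letting $\eta\to0$ and exchanging the roles gives $U_\infty(0,y)=U'_\infty(0,y')$. This proves \eqref{Phi} for $\tau=0$. The general case follows by using the sequence $s_j+\tau$.

Thus $W_\infty$ does not depend on $\tau$, and by \eqref{M} the functions $g(s_j+\tau,y)$ converge weakly to $\frac12W_\infty''(y)$. By Lemma \ref{source}, $W_\infty''$ decays exponentially in both directions. Together with \eqref{match}, this shows that the limit
\[
\mathfrak b=\lim_{y\to\infty}\big(e^y\Phi(y)-y\big)
\]
exists. Hence $W_\infty(y)=A(y-\ln A+\mathfrak b)+o(1)$ as $y\to\infty$, and integration by parts gives
\begin{equation}\label{moment}
\int_\R y\,W_\infty''(y)\,dy=A(\ln A-\mathfrak b).
\end{equation}

\medskip
{\it\underline{Convergence of the amplitude}}.
Let $\psi=h^{-1}f(z)$ with $z=hy$. Then
\[
\tfrac12\partial_y^2\psi+(\kappa-\ep y)\psi=0,\qquad \partial_s\psi=\frac{\vartheta\ep}{3h}(f-zf').
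\]
Put $I(s)=\int W\psi\,dy=A(s)/(2\ep)$. Testing $\cM_0W=g$ against $\psi$ gives
\[
I'=\int g\psi\,dy+\frac12\int hW(s,z/h)\Big(f+zf'+\frac\vartheta3(f-zf')\Big)dz+O(h).
\]
Along $s_j$ we have $\psi\to y$. Also $\int_0^\infty zff'\,dz=-\frac12$. By \eqref{outer} and \eqref{moment},
\[
I(s_j+1)-I(s_j)\to\frac A2\Big(\ln A-\mathfrak b+\frac{1+\theta}2\Big).
\]
Every sequence tending to infinity has a subsequence to which this applies. Since $(\ln\ep)'=-\vartheta\ep$, the bounded function $d(s)=\ln A(s)-\mathfrak b+(1-\theta)/2$ satisfies
\[
d(s+1)-d(s)=\ep(s)\big(d(s)+o(1)\big),\qquad s\to\infty .
\]
Suppose that $|d(s)|\ge\eta>0$ for a sufficiently large $s$. Then $|d(s+i)|$ increases by at least $\eta\,\ep(s+i)/2$ at each step. This contradicts boundedness, because $\int^\infty\ep=\infty$. Hence $A(s)\to A_*$, and \eqref{outer} gives \eqref{profile}.

\subsubsection{\bf Step 2}
Define
\begin{equation}\label{Hn}
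\mathcal H_n=\frac{e^{\mathfrak b-1/2}}{2^{2/3}\,\delta_0^n\,\Ai'(-a)} .
\end{equation}
Let $E$ be a convex body, and let $\delta=\delta(u)\to0$ with $\ln(1/\delta)=O(\ln u)$. We prove that
\begin{equation}\label{small}
\pk{\sup_{\delta E}Z>u}\sim\delta^nv_n(E)\,\Theta(u).
\end{equation}

Put $\lambda=1/q(s_u)$, $h_u=h(s_u)$ and
\[
\Lambda(s)=\frac s2+\lambda b(s)-\frac{\lambda^2w(s)}2,\qquad
\cT=\frac{e^{s_u/2-\lambda^2(1-w(s_u))/2}}{\lambda\sqrt{2\pi}} .
\]
Then $\Lambda'=\frac12(1-\lambda q)^2+\lambda q\kappa$. By \eqref{su} and Mills' ratio,
\begin{equation}\label{ThT}
\delta_0^n\,\Theta(u)\sim A_*h_u^{-2}\,\cT/\Ai'(-a).
\end{equation}

Let $\cI_s\phi=e^{s/2}\,\E\,\phi(u-\sqrt{1-w(s)}\,\zeta)$. Then $\cI_s\cP_{s,s'}=\cI_{s'}$, and $Z$ exceeds $u$ on $Q_s$ with probability $e^{-s/2}\cI_sU(s)$. Completing the square in the normal density gives
\begin{equation}\label{tilt}
\cI_s\phi=\cT\,e^{\Lambda(s)-\Lambda(s_u)}\,\lambda q\int_\R e^{\lambda qy}\phi(b+qy)\,\omega(s,y)\,dy,
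\end{equation}
where $b,q,w$ are evaluated at $s$ and
\[
\omega(s,y)=\frac1{\sqrt{1-w}}\exp\Big(-\frac{(u-b-qy-\lambda(1-w))^2}{2(1-w)}\Big)\le\sqrt2 .
\]

\medskip
{\it\underline{The asymptotics on one cube}}.
Fix $K>0$ and put $s_K=s_u-K/h_u^2$. As $u\to\infty$,
\[
\lambda q(s_K)-1\sim\frac{Kh_u}2,\qquad \Lambda(s_u)-\Lambda(s_K)\to\frac{K^3}{24}+\frac{aK}2 .
\]
Also $\omega(s_K,z/h_u)\to1$, by \eqref{su} and $q/\ep\to0$. By \eqref{profile}, Lemma \ref{apriori} and dominated convergence,
\[
\frac{h_u^2}{\cT}\,\cI_{s_K}U(s_K)\to A_*\,e^{-K^3/24-aK/2}\int_0^\infty e^{Kz/2}f(z)\,dz .
\]
By \eqref{airy}, the right side tends to $A_*/\Ai'(-a)$ as $K\to\infty$.

Define $\bar s$ by $\lambda q(\bar s)=1+c_0$. On $[\bar s,s_u]$ the function $\ep$ changes by a bounded factor, so $\Lambda'\ge ch_u^2$ there. Lemma \ref{source} and \eqref{tilt} give
\[
\int_{\bar s}^{s_K}\cI_sN(s)\,ds\le C\cT\int_{\bar s}^{s_K}e^{\Lambda(s)-\Lambda(s_u)}ds\le Ce^{-cK}h_u^{-2}\,\cT .
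\]
Apply $\cI_{\bar s}$ to \eqref{duh}, and let $u\to\infty$ and then $K\to\infty$. In view of \eqref{ThT},
\begin{equation}\label{onecube}
\pk{\sup_{Q_{\bar s}}Z>u}\sim v_n(Q_{\bar s})\,\Theta(u).
\end{equation}
We have $\ln u=\int_{s_0}^{\bar s}\ep+O(1)=o(\bar s)$, so $\ell_{\bar s}=o(\delta)$. Covering $\delta E$ by $\bar s$-cubes gives the upper bound in \eqref{small}.

\medskip
{\it\underline{The lower bound}}.
Fix $\eta>0$. Place $\bar s$-cubes in $\delta E$ on a grid whose spacing is $1+\eta$ times their side, and let $B_i$ be their exceedance events. Then
\[
\pk{\bigcup_iB_i}\ge\sum_i\pk{B_i}-\sum_i\pk{B_i\cap\bigcup_{j\ne i}B_j}.
\]
By \eqref{onecube}, and since $\eta$ is arbitrary, it suffices to show that the last sum is $o(\delta^n\Theta(u))$.

Cover the chosen cubes by $O(\delta^ne^{s_u/2})$ $s_u$-cubes, and let $I$ be one that meets the $i$th cube. The cubes with $j\ne i$ can be covered by $s$-cubes at distance at least $2\ell_s$ from $I$. Here $s$ runs over large integers not exceeding $\bar s+C_\eta$, and at most $C$ cubes are needed for each $s$. By Lemma \ref{two}, the sum is at most
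\begin{equation}\label{dsum}
C\delta^n\sum_{s\le\bar s+C_\eta}\cI_s\big[U(s)\,\cP_{s,s_u}U(s_u)\big].
\end{equation}

Let $\Delta=w(s)-w(s_u)$ and $p=c_*/q(s)$, where $0<c_*\le\frac12$. By \eqref{crude}, $U(s,x)\le Ce^{-p(x-b(s))}$. Insert this for the first factor in \eqref{dsum}, use \eqref{tilt} with $\omega\le\sqrt2$, and integrate out the Gaussian variable in $\cP_{s,s_u}$. The term with index $s$ is then at most
\[
C\cT\,e^{-p(\lambda\Delta-b(s)+b(s_u))+p^2\Delta/2}\int_\R e^{(1-p/\lambda)y}\,U\big(s_u,b(s_u)+y/\lambda\big)\,dy .
\]
Since $p\le c_*\lambda$, Lemma \ref{apriori} bounds the integral by $Ch_u^{-2}$.

To estimate the exponent, note that $\lambda q\ge1$ on $[s,s_u]$. Moreover, $\lambda q-1\ge c\lambda q$ on $[s,s+c/\ep(s)]$, because $s\le\bar s+C_\eta$. Therefore
\[
\lambda\Delta-b(s)+b(s_u)\ge\int_s^{s_u}q(\lambda q-1)\ge\frac{c\lambda q(s)^2}{\ep(s)},
\qquad\text{while}\quad\Delta\le\frac{Cq(s)^2}{\ep(s)} .
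\]
For small $c_*$ the term is thus at most $C\Theta(u)e^{-c/\varrho_s}\le C\Theta(u)\varrho_s^2$, where $\varrho_s=\ep(s)/(\lambda q(s))$. Since $\varrho_s$ is the derivative of $1/(\lambda q)$, we have $\sum_s\varrho_s\le C$. Also $\max_s\varrho_s\to0$, because $\varrho_s\le\ep(s)$ and $\lambda\to\infty$. Hence \eqref{dsum} is $o(\delta^n\Theta(u))$, and \eqref{small} follows.

\subsubsection{\bf Step 3}
By \eqref{su} and \eqref{basic}, $ds_u/du\le2q/\ep\to0$ and $\lambda=u+o(1)$. Differentiating $\Theta$ therefore gives
\begin{equation}\label{deriv}
(\ln\Theta)'(u)=-u+o(1).
\end{equation}
By \eqref{small}, we also have $\Theta(u)\ge\Psi(u)$ for large $u$.

Let $J(u)$ be the integral in the theorem. By {\bf A2} and the assumption on $\cA$, we have $J(u)\ge u^{-C_0}$ for some $C_0$. Partition $\R^n$ into cubes of side $\delta=u^{-C_1}$. Choose $C_1>C_0$ so large that the oscillation of $\sigma$ on each cube is $o(u^{-2})$.

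Fix a small $\eta>0$. Let $I\subset\cA$ be one of these cubes, possibly shrunk about its center $\bz$ by the factor $1-\eta$. By \eqref{corr} and \eqref{gam}, for any $\eta'>0$ and large $u$,
\[
\gamma\big((1-\eta')G'(\bt-\bt')\big)\le1-r(\bt,\bt')\le\gamma\big((1+\eta')G'(\bt-\bt')\big),\qquad\bt,\bt'\in I .
\]
Here $G'$ approximates $G(\bz)$ and is taken from a finite set depending on $\eta'$. Apply Slepian's inequality and \eqref{small}, and let $\eta'\to0$. Uniformly in $I$ and in $u'\in[u/2,2u]$, we obtain
\begin{equation}\label{cell}
\pk{\sup_IX/\sigma>u'}\sim v_n(I)\,|\det G(\bz)|\,\Theta(u').
\end{equation}
For a cube that meets $\partial\cA$, the same argument gives the upper bound $C\delta^n\Theta(u')$.

The cubes meeting $\partial\cA$ have total volume $O(\delta)=o(J(u))$, so they are negligible. By \eqref{deriv}, the cubes on which $u^2(1-\sigma)>(C_0+1)\ln u$ contribute $O(u^{-C_0-1}\Theta(u))$, which is negligible too. On the remaining cubes,
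\[
\Theta(u/\sigma(\bt))\sim\Theta(u)\,e^{-u^2(1-\sigma(\bt))}
\]
uniformly. Summing \eqref{cell} proves the upper bound.

For the lower bound, apply Bonferroni's inequality to the shrunken cubes. The single sum is $((1-\eta)^n+o(1))J(u)\Theta(u)$. Points in different cubes are at least $\eta\delta$ apart. Since $w(C\ln u)=u^{-o(1)}$, their correlation is at most $1-u^{-1/2}$. Apply the Borell--TIS inequality to the sum of the normalized field at the two points. The joint exceedance probability is at most
\[
\exp\Big(-\frac{(u-C)^2}{2-u^{-1/2}}\Big)\le e^{-u^{3/2}/5}\,\Psi(u).
\]
There are polynomially many pairs, so the double sum is negligible. Letting $\eta\to0$ completes the proof. \hfill$\Box$

\section{Proof of Proposition \ref{P1}}

Here $q(s)^2=\beta w(s)/s$, $\ep(s)=(\beta+1)/(2s)$ and $\theta=2/(\beta+1)$, and $S$ solves $uq(S)=1$. Integration gives
\[
u^2w(S)=\frac S\beta,\qquad ub(S)=\frac{2S}{\beta-1}-\frac{3a(\beta+1)^{2/3}}{3\beta+1}S^{1/3}.
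\]
By \eqref{su}, $s_u\sim S$ and $uq(s_u)=1+O(S/u^2)$. Hence $s_u-S=O(S^2/u^2)$. At $s=s_u$,
\[
\frac s2-\frac{(u-b)^2}{2(1-w)}=-\frac{u^2}2+\Big(\frac s2+ub-\frac{u^2w}2\Big)+O\Big(\frac{S^2}{u^2}\Big).
\]
The expression in brackets has a bounded derivative between $S$ and $s_u$, so it may be evaluated at $S$. The claim follows from Mills' ratio and the identity
\[
\frac12+\frac2{\beta-1}-\frac1{2\beta}=\frac{(\beta+1)^2}{2\beta(\beta-1)} .
\]
\hfill$\Box$

\section{Proof of Proposition \ref{P2}}

Write $\boldsymbol X=(X_1,\ldots,X_m)$ and $c_m=2^{(3-m)/2}\sqrt\pi/\Gamma(m/2)$. We repeat Step 3 with cubes of side $1/u$. For unit vectors $\boldsymbol e,\boldsymbol e'$, the variance of $\langle\boldsymbol e,\boldsymbol X(\bt)\rangle+\langle\boldsymbol e',\boldsymbol X(\bt')\rangle$ is at most $2+2|r(\bt,\bt')|$, so the double sum is again negligible. It remains to show that the estimates for one cube $I$, intersected with $\cA$ if necessary, hold for $\chi$ with the extra factor $c_mu^{m-1}$.

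Fix $\bz\in I$ and write $X_i(\bt)=r(\bt,\bz)X_i(\bz)+R_i(\bt)$. The fields $R_i$ are independent and identically distributed, and they are independent of $\boldsymbol X(\bz)$. Rotate $\boldsymbol X(\bz)$ onto the first axis. Then $\chi^2$ has the law of $V^2+\sum_{i\ge2}R_i^2$, where
\[
V(\bt)=r(\bt,\bz)\chi(\bz)+R_1(\bt).
\]
Both $\sup_I\E R_i^2$ and $\E\sup_I|R_i|$ tend to $0$ uniformly in $I$. By the Borell--TIS inequality, $\pk{\sup_I|R_i|>\eta u}=O(e^{-u^2})$ for every $\eta>0$, and $T=\sup_I\sum_{i\ge2}R_i^2$ satisfies $\E e^{2T}\to1$.

Let $u'\in[u/2,u]$. Up to a negligible error, only the values $\chi(\bz)=u'(1+o(1))$ contribute to $\pk{\sup_IV>u'}$. The same holds for $X(\bz)$ and $\pk{\sup_IX>u'}$. At $x>0$, the ratio of the chi density to the normal density is $c_mx^{m-1}$. Hence \eqref{cell} and the upper bound following it hold for $V$ with the factor $c_m(u')^{m-1}$. Finally,
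\[
\pk{\sup_IV>u}\le\pk{\sup_I\chi>u}\le\pk{\sup_IV>u-\frac Tu,\ T\le\frac{u^2}2}+O(e^{-u^2}).
\]
The variable $T$ is independent of $V$, and $\Theta(u-T/u)\le e^{2T}\Theta(u)$ for $T\le u^2/2$ by \eqref{deriv}. This proves the claim. \hfill$\Box$

\section{Appendix: proof of Lemma \ref{apriori}}

We use the frame \eqref{M} with shift $\mu$. Let $\psi=h^{-1}f(z)$ with $z=hy$. Then
\begin{equation}\label{res}
\cM_\mu\psi=\bigg(\ep\Big[\frac\vartheta3-\mu+\Big(1-\frac\vartheta3\Big)\frac{zf'}f\Big]+\rho\bigg)\psi .
\end{equation}
For $z>0$ we have $zf'/f\le C-z$ and $\rho=o(\ep)(1+z)$.

\medskip
{\it\underline{Upper bound}}.
Take $\mu$ large and positive. By \eqref{res}, the function $\overline U=10\,e^{-\nu y}\psi$ satisfies $\cL\overline U\le0$ for $y>0$. Moreover, $\overline U\ge1$ at $y=1$.

Start at a point $(s,x)$ with $y\ge1$. Let $x_v$, $v\ge s$, be a Brownian motion from $x$ with variance rate $q(v)^2$. Stop it when $y=1$ or at a time $S$, whichever comes first. For $\eta>0$, the process $e^{(v-s)/2}U(v,x_v+\eta)$ is a submartingale by \eqref{duh}, while $e^{(v-s)/2}\overline U(v,x_v)$ is a nonnegative supermartingale. If the motion is stopped at time $S$, then $x_S\ge0$. Hence
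\[
U(s,x+\eta)\le\overline U(s,x)+e^{(S-s)/2}U(S,\eta).
\]
We have $\E\sup_{Q_S}Z_S=\E\sup_{Q_S}Y_\infty\to0$. By the Borell--TIS inequality, $U(S,\eta)\le e^{-\eta^2/(8w(S))}$ for large $S$, so the last term tends to $0$ by \eqref{basic}. Letting $\eta\to0$ gives $U\le\overline U$ for $y\ge1$. Together with $U\le1$, this yields the upper bound after returning to the frame $\mu=0$.

\medskip
{\it\underline{Lower bound}}.
Put $\psi_0=e^{-2\ep y^2}\psi$. From \eqref{res},
\[
\cM_\mu\psi_0=\bigg(\ep\Big[\frac\vartheta3-\mu-2-\Big(3+\frac\vartheta3\Big)\frac{zf'}f\Big]+(4+2\vartheta)\ep^2y^2+\rho\bigg)\psi_0 .
\]
Take $\mu$ so negative that $\cM_\mu\psi_0\ge\ep\psi_0$ for $y>0$. For $-1\le y\le0$ we have $\cM_\mu\psi_0=O(\ep)$.

Let $\varphi$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
\[
V=\psi_0+\tfrac14e^{-y/2}\varphi(hy).
\]
Then $V<0$ at $y=-1$ and $V>0$ for $y\ge0$. We have the following bounds.\\
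$\diamond$ For $-1\le y\le1/h$: $\cM_\mu V\ge ce^{-y/2}$ and $|V|+|\partial_yV|\le C(2+y)$.\\
$\diamond$ For $y\ge1/h$: $\cM_\mu V\ge\ep\psi_0/2$, $|V|+|\partial_yV|\le Cy\psi_0$ and $\psi_0\le Cy$.\\
In both ranges $\cM_\mu V\ge ce^{-\nu y}(\partial_yV-\nu V)^2$. So for $\eta>0$ the function $\underline U=\eta e^{-\nu y}V$ satisfies
\begin{equation}\label{sub}
\cL\underline U\ge\frac c\eta\,q^2(\partial_x\underline U)^2,\qquad y\ge-1 .
\end{equation}

Fix $(s,x)$ with $y\ge0$. For $v\ge s$ put $x_v(\bt)=x-Y_v(\bt)+Y_s(\bt)$, and let $\tau_{\bt}$ be the first zero of $v\mapsto\underline U(v,x_v(\bt))$. Define
\[
\Sigma_v=\frac{e^{(v-s)/2}}{v_n(Q_s)}\int_{Q_s}\underline U(v,x_v(\bt))\,1_{\{v<\tau_{\bt}\}}\,d\bt .
\]
By It\^o's formula, the drift of $\Sigma_v$ is the same expression with $\cL\underline U$ in place of $\underline U$. The covariation rate of $x_v(\bt)$ and $x_v(\bt')$ is $q^2k((\bt-\bt')/\ell_v)$, and $\int k(\bt/\ell_v)\,d\bt=Ce^{-v/2}$. By the Cauchy--Schwarz inequality,
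\[
\frac{d\langle\Sigma\rangle_v}{dv}\le\frac{Ce^{(v-s)/2}}{v_n(Q_s)}\int_{Q_s}q^2(\partial_x\underline U)^2\,1_{\{v<\tau_{\bt}\}}\,d\bt .
\]
By \eqref{sub}, $e^{-\Sigma_v}$ is a supermartingale once $\eta$ is a sufficiently small constant.

On the event $\{\sup_{Q_s}(Y_\infty-Y_s)<x\}$, the functions $x_v$ are bounded below by a positive random constant for large integers $v$. There $\Sigma_v\le C\exp((v-s)/2-c/q(v))$ with a random $c>0$, and this tends to $0$ by \eqref{basic}. The event therefore has probability at most $\exp(-\underline U(s,x))$.

The field $Z_s$ has the same variance as $Y_\infty-Y_s$ and smaller covariances. By Slepian's inequality and the continuity of $U$, we get $U\ge1-\exp(-\underline U)$. Since $\underline U$ is bounded, this gives the lower bound after returning to the frame $\mu=0$. \hfill$\Box$

\end{document}
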